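\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thmint}{Theorem}
\renewcommand{\thethmint}{\Alph{thmint}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\df}{\mathfrak d}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Res}{Res}

\title{Locally conformally K\"ahler manifolds of K\"ahler homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Vaisman's conjecture on the topology of compact locally conformally K\"ahler manifolds in every odd complex dimension, and in every even dimension when the first Betti number is different from two. The main obstruction is the vanishing of certain cup products with the Lee class.
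\end{abstract}

\maketitle

\section{Introduction}

A Hermitian form $\omega$ on a complex manifold $M$ is \emph{locally conformally K\"ahler} (\emph{LCK} for short) if $d\omega=\theta\wedge\omega$ for a closed $1$-form $\theta$, the \emph{Lee form}. It is \emph{strict} if $\theta$ is not exact. Vaisman \cite{Va} proved that a compact strict LCK manifold of complex dimension at least two carries no K\"ahler metric.

Several questions in Hermitian geometry ask how far this incompatibility goes. One of them, due to Yau, Zhao and Zheng \cite{YZZ}, concerns the pluriclosed manifolds with parallel Bismut torsion classified by Barbaro, Pediconi and Tardini \cite{BPT}. Others concern pluriclosed and balanced metrics in general \cite{AO,OV2}. Balanced metrics have recently been excluded \cite{GO}, and so have product manifolds \cite{St}.

The oldest of these questions is topological. Vaisman conjectured in \cite{Va} that a compact LCK manifold satisfying the topological restrictions of K\"ahler manifolds admits a K\"ahler metric. We read this as follows: \emph{a compact strict LCK manifold is never homotopy equivalent to a compact K\"ahler manifold}. The statement is known for surfaces and for LCK manifolds with potential, where $b_1$ is odd (see \cite{OV1}). Vaisman also expected that some odd-degree Betti number is always odd, but Oeljeklaus and Toma \cite{OT} disproved this. Our main result is the following.

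\begin{thmint}\label{A}
Let $M$ be a compact strict LCK manifold of complex dimension $n\geq 3$. If $n$ is odd, or if $b_1(M)\neq 2$, then $M$ is not homotopy equivalent to a compact K\"ahler manifold.
\end{thmint}

No assumption is made on the existence of a potential or on the rank of the Lee class. The theorem does not settle the whole conjecture: our argument leaves open the case in which $n$ is even and every connected finite cover of $M$ has $b_1=2$.

To describe the obstruction, let $\hat M\to M$ be the smallest cover on which $\theta$ is exact, and let $\Gamma\simeq\Z^r$ be its deck group. Write $\theta=-df$ and $g^*f=f+a(g)$ for $g\in\Gamma$, so that $e^f\omega$ is K\"ahler. We call $\omega$ \emph{liftable} if
\begin{equation}\label{lift}\tag{$\star$}
e^f\omega=\sum_{g\in\Gamma}e^{-a(g)}g^*c+d\beta ,
\end{equation}
where $c$ is a closed compactly supported $2$-form on $\hat M$ and $g^*\beta=e^{a(g)}\beta$ for all $g$. In other words, the Morse--Novikov class of $\omega$ comes from $H^2_c(\hat M;\R)$. This holds if that class vanishes. It also holds if $M$ has the homotopy type of a compact K\"ahler manifold (Lemma \ref{jump}).

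\begin{thmint}\label{B}
Let $(M,\omega)$ be a compact strict LCK manifold of complex dimension $n\geq3$, with $\omega$ liftable. Then
$$
\int_M\theta\wedge\gamma\wedge b\wedge b'=0\qquad\text{for all }[\gamma]\in H^1(M;\R)\text{ and }[b],[b']\in H^{n-1}(M;\R).
$$
\end{thmint}

Theorem \ref{B} is an analogue of the vanishing of cup products on links of isolated singularities \cite{Bu,PP}. The region $f\to-\infty$ of $\hat M$ plays the role of the singular point, and the integral is the flux of $\gamma\wedge b\wedge b'$ into it. For links one uses a resolution, which is not available here. We vary the K\"ahler metric of $\hat M$ by potentials instead.

The proof rests on two estimates. First, classes of degree $n-1$ have representatives whose $L^2$ norm near the singular end stays bounded as the metric varies. This is in the spirit of the $L^2$ theory of singular varieties \cite{Oh}. Second, the metric can be chosen so that $\gamma$ has a bounded representative and a cut-off function has small gradient. Here we adapt the mass concentration method of Demailly and P\u aun \cite{DP}, in the form found by Chiose \cite{Chi} and Popovici \cite{Po}. The resulting bound on $1$-forms is of the kind studied by Dinh and Sibony \cite{DS}. We also use the positivity of the degree of the Lee class, conjectured by Ornea and Verbitsky \cite{OV2} and proved by Gentili and Otiman \cite{GO} and by Pan, Sheng and You \cite{PSY}.

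Section \ref{s2} introduces the setting and the class of potentials. Sections \ref{s3} and \ref{s4} treat forms of degree $n-1$ and of degree one, respectively. Theorem \ref{B} is proved in Section \ref{s5}, and Theorem \ref{A} in Section \ref{s6}.

\section{Preliminaries}\label{s2}

From now on $M$ is compact and connected, $n\geq3$, and $\omega$ is a strict LCK form. After a conformal change we may assume that $\omega$ is Gauduchon, that is, $dd^c\omega^{n-1}=0$. Here $d^c=i(\db-\partial)$, and $J$ acts on $1$-forms so that $Jdu=d^cu$. We write $A\lesssim B$ if $A\leq CB$ for a constant $C$ depending only on $(M,\omega)$ and on fixed forms such as $c,\beta,\gamma,b,b'$.

\subsection{The suspension of the K\"ahler cover}

To treat all ranks $r$ at once, we work on $\cM=M\times\R$, with coordinate $t$ on $\R$, foliated by $\ker(dt+\theta)$. Equivalently, $\cM=(\hat M\times\R)/\Gamma$, where $g(x,\tau)=(gx,\tau-a(g))$ and $t=\tau+f(x)$. The leaves are the copies $\hat M\times\{\tau\}$. We use foliation charts $(z,\tau)$, where $z$ is a holomorphic chart of $M$.

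\emph{All forms, metrics and differential operators on $\cM$ are taken along the leaves.} Thus a form on $\cM$ is a $t$-dependent form on $M$, and $d=d_M-\theta\wedge\partial_t$. The form
$$\Omega=e^t\omega$$
is K\"ahler, and we put $\Omega_u=\Omega+dd^cu$ and $\Delta u=\operatorname{tr}_\Omega dd^cu$. Translations in $t$ commute with $d$ and $d^c$.

For a top-degree form $\alpha$ we set $\int\alpha=\int_\R\big(\int_M\alpha\big)dt$. Stokes' formula holds for compactly supported forms. We write $|E|=\int_E\omega^n$ and $S_T=\{T\leq t\leq T+1\}$. Norms without a subscript refer to $\Omega$.

The \emph{flux} of a closed $(2n-1)$-form $\Psi$ on $\cM$ is
$$\Fl(\Psi)=\int d\varphi\wedge\Psi ,$$
where $\varphi$ is any smooth function equal to $0$ for $t\ll0$ and to $1$ for $t\gg0$. It is independent of $\varphi$ and vanishes on exact forms. If $\Psi$ comes from $M$, then $\Fl(\Psi)=-\int_M\theta\wedge\Psi$. We fix one such function $\xi(t)$, with $\xi=0$ for $t\leq0$ and $\xi=1$ for $t\geq1$.

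\begin{lemma}\label{cut}
If $\omega$ is liftable, there are $C_0>0$ and a closed real $2$-form $\Omega'$ on $\cM$ such that $\Omega'=\Omega$ for $t\geq C_0$ and $\Omega'=0$ for $t\leq-C_0$.
\end{lemma}

\begin{proof}
Take $\Omega'=\sum_g\xi(\tau-a(g))e^{\tau-a(g)}g^*c+d(\xi(t)e^\tau\beta)$. This form is closed and $\Gamma$-invariant. On the support of $g^*c$ we have $\tau-a(g)=t+O(1)$, so the claim follows from \eqref{lift}.
\end{proof}

\begin{lemma}\label{hardy}
There is $\Phi_0>0$ on $M$ such that $\Phi=e^{-t}\Phi_0$ satisfies $-\Delta\Phi=e^{-2t}$. Consequently
\begin{equation}\label{H}
\int G^2e^{-t}\,\Omega^n\lesssim\int|dG|^2\,\Omega^n
\end{equation}
for all $G$ in the completion $\cH$ of $C_c^\infty(\cM)$ for the norm on the right.
\end{lemma}

\begin{proof}
The Gauduchon condition says that $e^{-(n-1)t}$ is harmonic. As $n\geq3$, the function $e^{-t}$ is superharmonic, strictly so where $\theta\neq0$. Hence the elliptic operator $Pv=-e^{2t}\Delta(e^{-t}v)$ on $M$ satisfies $P1\geq0$ and $P1\not\equiv0$. By the maximum principle it is invertible and $\Phi_0=P^{-1}1$ is positive. Inequality \eqref{H} follows by multiplying $-\Delta\Phi$ by $G^2/\Phi$ and integrating by parts.
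\end{proof}

\subsection{Admissible potentials}

For a $(1,1)$-form $\alpha\geq0$ put
$$\df(\alpha)=\big(1-(\alpha^n/\Omega^n)^{1/n}\big)_+ .$$
This is a convex non-increasing function of $\alpha$, and $\df(\Omega)=0$.

\begin{definition}
A smooth function $U\leq0$ on $\cM$ is \emph{admissible} if $\Omega_U\geq0$, $U=0$ for $t\gg0$, and $U$ is constant for $t\ll0$. Its \emph{defect} is $\cD(U)=\int\df(\Omega_U)\,\Omega^n$.
\end{definition}

Admissible functions belong to $\cH$ and form a convex set, on which $\cD$ is convex. If $F$ is convex with $F(0)=0$ and $0\leq F'\leq1$, then
\begin{equation}\label{conv}
\Omega_{F(U)}=(1-F')\Omega+F'\Omega_U+F''dU\wedge d^cU ,
\end{equation}
so $F(U)$ is admissible and $\cD(F(U))\leq\cD(U)$.

When $\Omega_U\geq\Omega/2$, we set $Q=\Omega_U^n/\Omega^n$ and
$$R_U=(Q-1-\log Q)+(\Delta U-\log Q).$$
Both brackets are non-negative. Diagonalizing $dd^cU$ gives
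\begin{equation}\label{R}
\min\{|dd^cU|^2,|dd^cU|\}\lesssim R_U,\qquad Q\lesssim1+R_U .
\end{equation}

\begin{lemma}\label{basic}
Let $U$ be admissible.
\begin{itemize}
\item[i)] $\int_{S_T}|U|\,\omega^n\lesssim e^{-(n-1)T}\cD(U)$ for every $T\in\R$.
\item[ii)] If $\Omega_U\geq\Omega/2$, then $\int R_U\Omega^n\lesssim\cD(U)$.
\item[iii)] Let $\Omega_U\geq\Omega/2$, and let $w(t)>0$ satisfy $w=1$ for $t\leq T_1$ and $|w'|+|w''|\lesssim w$. If $e^{-T_1}\sup|U|$ is smaller than a fixed constant, then
$$\int wR_U\Omega^n\lesssim\int w\,\df(\Omega_U)\Omega^n+\int_{t\geq T_1}|U|e^{-t}w\,\Omega^n .$$
\end{itemize}
\end{lemma}

\begin{proof}
The arithmetic--geometric mean inequality gives $(\Delta U)_-\leq n\,\df(\Omega_U)$. Fix a concave non-decreasing function $F$ with $F(y)=y$ on $[0,\max\Phi_0]$ and $F$ equal to a constant $F_\infty$ for large $y$. Then $\varrho=F(e^T\Phi)$ is superharmonic, and $-\Delta\varrho\gtrsim e^{-T}$ on $S_T$. Hence
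$$e^{-T}\int_{S_T}|U|\,\Omega^n\lesssim\int U\Delta\varrho\,\Omega^n=\int(\varrho-F_\infty)\Delta U\,\Omega^n\lesssim\cD(U),$$
which is i).

For the other claims, note that $-\log Q\lesssim\df(\Omega_U)$. By Stokes' formula,
$$\int w(Q-1+\Delta U)\Omega^n=\int U\,dd^cw\wedge\Big(n\Omega^{n-1}+\sum_{j=0}^{n-1}\Omega_U^j\wedge\Omega^{n-1-j}\Big).$$
For $w=1$ this vanishes, which gives ii). In general it is $\lesssim\int_{t\geq T_1}|U|e^{-t}w(1+R_U)\Omega^n$, and the term containing $R_U$ can be absorbed.
\end{proof}

We shall use the following \emph{closing operation} three times. Fix a non-increasing function $\beta_0$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, with $|\beta_0'|+|\beta_0''|\lesssim\beta_0^{1/2}$. Given $K\geq1$, $0<\eta<1$ and $T$ with $e^T/K$ large, put $m=-K\beta_0(t-T)$, so that $\Omega_m\geq\Omega/2$. For a function $v\leq\eta$ on $\{t\leq T+2\}$ define
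$$v^*={\max}_\eta(v-3\eta,\,m).$$
Here $\max_\eta$ is a regularized maximum, equal to the maximum when its arguments differ by at least $\eta$. Then $-K\leq v^*\leq0$, and $v^*=0$ for $t\geq T+1$. Moreover,
\begin{equation}\label{close}
\begin{gathered}
\Omega_{v^*}\geq p\,\Omega_v+(1-p)\Omega_m,\\
\int(1-p)\df(\Omega_m)\Omega^n\lesssim Ke^{(n-1)T}\big(\eta^{1/2}+|S_T\cap\{v<-\eta\}|\big),
\end{gathered}
\end{equation}
where $0\leq p\leq1$, $p=0$ on $\{v\leq m+2\eta\}$ and $p=1$ on $\{v\geq m+4\eta\}$. Indeed, $\df(\Omega_m)$ is supported in $S_T$ and is $\lesssim Ke^{-T}\beta_0^{1/2}$. At a point where $p<1$, either $K\beta_0\leq5\eta$ or $v<-\eta$.

\begin{lemma}\label{descent}
For all $K\geq1$ and $\delta>0$ there is an admissible $V\geq-K$ with $V=-K$ for $t\ll0$ and $\cD(V)\leq\delta$.
\end{lemma}

\begin{proof}
The form $dd^ct=-dJ\theta$ is defined on $M$. By \cite{GO,PSY}, $\int_Mdd^ct\wedge\omega_G^{n-1}>0$ for every Gauduchon form $\omega_G$. By Lamari's lemma \cite[Lemme 3.3]{La}, its Bott--Chern class contains a positive current. Demailly's regularization \cite{De} then gives, for each $\varepsilon>0$, a function $q_\varepsilon\leq0$ on $M$ with $dd^c(t+q_\varepsilon)\geq-\varepsilon\omega$. The $q_\varepsilon$ are bounded in $L^1$, and each is smooth outside an analytic set along which it tends to $-\infty$.

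Fix $T$ with $e^T/K$ large. For small $\lambda>0$, apply the closing operation to $v=\lambda(t+q_\varepsilon)$, with $\varepsilon=e^{-K/\lambda}$ and $\eta=\lambda^{1/2}$. Where $p>0$ we have $t>-K/\lambda$, hence $\Omega_v\geq(1-\lambda)\Omega$. So $v^*$ is admissible, and \eqref{close} shows that $\cD(v^*)\to0$ as $\lambda\to0$.
\end{proof}

\section{Closed forms of degree $n-1$}\label{s3}

\subsection{Primitive representatives}

For $s\in\C$ put $d_s=d_M-s\theta\wedge$, so that $d(e^{st}x)=e^{st}d_sx$ for a form $x$ on $M$. Fix a degree $k$. Let $d_s^\dagger$ be the family of operators, affine in $s$, which is the $\omega$-adjoint of $d_s$ on the line $\re s=(k-n)/2$. We need three facts.

\begin{itemize}
\item[a)] For a $k$-form $x$ on $M$ and all $s$, we have $d^*(e^{st}x)=e^{(s-1)t}d_s^\dagger x$. Indeed, on the above line the density $\langle d(e^{st}\alpha),e^{st}x\rangle\Omega^n$ does not depend on $t$, and the identity follows by integration over $M$. Both sides are holomorphic in $s$.

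\item[b)] Let $x=\sum x_\nu$ be the decomposition of a $k$-form by Lefschetz level and bidegree. If $\re s=(k-n+1)/2$, then in $L^2(M,\omega)$
\begin{equation}\label{KI}
\sum_\nu\big(\|d_sx_\nu\|^2+\|d_s^\dagger x_\nu\|^2\big)=\|d_sx\|^2+\|d_s^\dagger x\|^2 .
\end{equation}
On this line the density $\langle(dd^*+d^*d)(e^{st}x),e^{st}x\rangle\Omega^n$ does not depend on $t$. Its integral over $M$ is the right-hand side of \eqref{KI}. The Laplacian of the K\"ahler form $\Omega$ preserves the decomposition, which proves the claim.

\item[c)] Put $P_s=d_s^\dagger d_s+d_sd_s^\dagger$. On any disc in $\C$, an equation $P_s\alpha=F_s$ with $F_s$ holomorphic reduces, by Fredholm theory, to a finite linear system with holomorphic coefficients. If it is solvable for all $s$ in a segment, it therefore has a meromorphic solution on the disc. The same holds for non-zero solutions of $P_s\alpha=0$.
\end{itemize}

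A form on $\cM$ is called \emph{polynomial} if it is a polynomial in $t$ whose coefficients are forms on $M$.

\begin{prop}\label{poly}
Let $b$ be a closed $(n-1)$-form on $M$. On $\cM$ it is cohomologous to $X+\Omega\wedge Y$, where $Y$ is closed and $X$ is a sum of closed, primitive, polynomial forms of pure type.
\end{prop}

\begin{proof}
Take $k=n-1$. On the line $\re s=-1/2$, Hodge theory solves $P_s\alpha=-d_s^\dagger b$, and $x=b+d_s\alpha$ satisfies $d_s^\dagger x=0$. By c) there is a meromorphic solution $\alpha(s)$ on a disc containing $-1/2$ and $0$. By analytic continuation, $d_s^\dagger x(s)=0$ and $d_sx(s)=-s\theta\wedge b$ on this disc.

Identity \eqref{KI} on the imaginary axis shows that each $d_sx_\nu(s)$ is holomorphic and vanishes at $s=0$. Hence the polynomial forms
$$X_\nu=\Res_{s=0}\big(s^{-1}e^{st}x_\nu(s)\big)$$
are closed. Their sum is $b+d\Res_{s=0}(s^{-1}e^{st}\alpha(s))$. The sum of the non-primitive ones has the form $\Omega\wedge Y$. Finally $dY=0$, because multiplication by $\Omega$ is injective in degree $n-2$.
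\end{proof}

\subsection{Changing the metric}

Put $\sigma=n-\frac{11}{10}$. A polynomial $(n-1)$-form $X$ satisfies $|X|^2\lesssim e^{-\sigma t}$ for $t\geq-C_0$, and it is square integrable on $\{t\leq0\}$. For an admissible $U$ with $\Omega_U\geq\Omega/2$ and a measurable set $B\subset\cM$, define
$$
\mathcal E(U,B)=1+\int_{|t|\leq C_0+1}|U|\,\omega^n+\int_{t\geq-C_0}(R_U+\mathbf 1_B)e^{-\sigma t}\,\Omega^n .
$$

\begin{prop}\label{hodge}
Assume that $\omega$ is liftable. Let $X$ be a closed, primitive, polynomial $(p,q)$-form with $p+q=n-1$. Let $U$ be admissible, with $h=\Omega_U\geq\Omega/2$. Then there is an $L^2$ form $\zeta$, which is a limit of exact forms in the sense of currents, such that for every measurable $B$
$$\int_B|X+\zeta|_h^2\,h^n\lesssim\mathcal E(U,B).$$
The implied constant depends on $X$, but not on $U$ or $B$.
\end{prop}

\begin{proof}
Let $\varkappa$ be the constant such that $\varkappa\,h\wedge\alpha\wedge\bar\alpha=|\alpha|_h^2h^n$ for $h$-primitive $(p,q)$-forms $\alpha$. We first construct $\zeta$, of type $(p,q)$, with
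\begin{equation}\label{zeta}
h^2\wedge(X+\zeta)=0,\qquad\varkappa\int h\wedge\zeta\wedge\bar\zeta\leq0 .
\end{equation}
In Steps 1 and 2, constants may depend on $U$.

Let $U_\infty$ be the value of $U$ for $t\ll0$. Each pure-type component of a closed form is $dd^c$-closed. Since $\Omega^2\wedge X=0$, we get
$$F:=h^2\wedge X=dd^cZ,\qquad Z=U(h+\Omega)\wedge X-2U_\infty\big((\Omega-\Omega')\wedge X\big)^{p+1,q+1},$$
and $Z$ has compact support.

\smallskip
\emph{Step 1: approximate solutions.} The metric $h$ is incomplete, so we first move its incomplete end far away. Take $V_j$ from Lemma \ref{descent} with $K=j$ and $\delta=1/j$, and set
$$W_j=\frac{V_j}8+\frac{V_j^2}{32j},\qquad H_j=h+dd^cW_j .$$
By \eqref{conv}, $H_j\geq h/2$ and $H_j\gtrsim\Omega_{V_j}+j^{-1}dV_j\wedge d^cV_j$. By Lemma \ref{basic}, $V_j\to0$ in $L^1_{\rm loc}$ and $\int R_{W_j}\Omega^n\to0$. Hence \eqref{R} provides sets $E_j$ such that
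\begin{equation}\label{good}
\sup_{\cM\setminus E_j}|H_j-h|_h\to0,\qquad\int_{E_j}H_j^n\to0 .
\end{equation}

Put $Z_j=\chi(V_j/j)Z$, where $\chi=1$ on $[-\frac14,0]$ and $\chi=0$ on $[-1,-\frac12]$. The forms $d\chi(V_j/j)$ and $dd^c\chi(V_j/j)$ are uniformly bounded for $H_j$. So $F_j=dd^cZ_j$ satisfies $\|F_j-F\|_{H_j}\to0$, and $\|dZ_j\|_{H_j}$ is bounded. The $H_j$-distance from $\supp Z_j$ to $\{V_j\leq-\frac34j\}$ is $\gtrsim\sqrt j$.

Now let $L$, $\Lambda$ and $\square=\db\db^*+\db^*\db$ refer to $H_j$. By the K\"ahler identities, the operator $\Lambda'=\square\Lambda+i\partial^*\db^*$ preserves $\ker\partial\cap\ker\db$. On the forms of degree $k$ in this space,
$$[\Lambda',L]=(n+1-k)\square,\qquad\square^2=\partial\db\,\db^*\partial^* .$$
After inverting the central element $\square$, the first relation defines an $\mathfrak{sl}_2$-action centred in degree $n+1$. So $L^2$ is invertible from degree $n-1$ to degree $n+3$. Clearing denominators gives an integer $l$ and a universal polynomial $E$ in $L,\Lambda',\square$, homogeneous of degree $l$ in the last two, such that
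$$L^2E\vartheta=\square^l\vartheta\quad\text{for all }\vartheta\in\ker\partial\cap\ker\db\text{ of degree }n+3 .$$
Moreover $\|E\vartheta\|\lesssim\|\square^l\vartheta\|$ if $\vartheta$ has compact support.

Choose $\psi$ such that $\psi(y^2)$ is a Schwartz function with Fourier transform supported in $[-1,1]$, and $1-\psi$ vanishes to order $l+2$ at $0$. Let $r_j$ be a small fixed multiple of $\sqrt j$, and put
$$\vartheta_j=\square^{-l-2}\big(1-\psi(r_j^2\square)\big)F_j,\qquad\zeta_j=-\square^2E\vartheta_j .$$
To define the functional calculus, modify $H_j$ on $\{V_j<-\frac34j\}$ to a complete Hermitian metric. By finite propagation speed \cite{Che,CGT}, $\vartheta_j$ is smooth and compactly supported in the region where nothing was changed. It is also killed by $\partial$ and $\db$. Thus $\zeta_j$ is $\partial\db$ of a compactly supported form, $\|\zeta_j\|_{H_j}$ is bounded, and
\begin{equation}\label{approx}
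\|H_j^2\wedge\zeta_j+F_j\|_{H_j}=\|\psi(r_j^2\square)F_j\|_{H_j}\lesssim r_j^{-1}\|dZ_j\|_{H_j}\to0 .
\end{equation}

\smallskip
\emph{Step 2: the limit.} Since $H_j\geq h/2$, we have $|\zeta_j|_hh^n\lesssim|\zeta_j|_{H_j}H_j^n$. By \eqref{good}, the restriction of $\zeta_j$ to $E_j$ tends to $0$ in $L^1$. Along a subsequence, its restriction to $\cM\setminus E_j$ converges weakly in $L^2(h)$ to a form $\zeta$. So $\zeta_j\to\zeta$ as currents, and \eqref{approx} gives the first relation in \eqref{zeta}.

By Stokes' formula, $\varkappa\int H_j\wedge\zeta_j\wedge\bar\zeta_j=0$. This integral is the squared norm of the primitive part of $\zeta_j$, plus the integral of a quadratic expression in the non-primitive part. The non-primitive part is determined algebraically by $H_j^2\wedge\zeta_j$. So the second summand converges to its analogue for $\zeta$, by \eqref{good} and \eqref{approx}. The first summand is weakly lower semicontinuous. This proves \eqref{zeta}.

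\smallskip
\emph{Step 3: the estimate.} Define a $(p,q)$-form $y$ by requiring $\langle\alpha,y\rangle_hh^n=\varkappa\,\Omega'\wedge\alpha\wedge\bar X$ for all $(p,q)$-forms $\alpha$. It vanishes for $t\leq-C_0$, and
\begin{equation}\label{y}
|y|_h^2h^n\lesssim|X|^2(1+R_U)\Omega^n .
\end{equation}
As $X+\zeta$ is $h$-primitive,
$$|X+\zeta-y|_h^2h^n=\varkappa\,h\wedge\zeta\wedge\bar\zeta+2\re\big(\varkappa\,(h-\Omega')\wedge\zeta\wedge\bar X\big)+I,$$
where $I=\varkappa(h-2\Omega')\wedge X\wedge\bar X+|y|_h^2h^n$. The first term has non-positive integral by \eqref{zeta}.

The second term has integral zero. To see this, let $\Omega'_D$ be $e^{-D}$ times the pull-back of $\Omega'$ by $t\mapsto t+D$. The form $(h-\Omega'-\Omega+\Omega'_D)\wedge\bar X$ is closed and compactly supported, so it pairs to zero with $\zeta$. On the other hand, $(\Omega-\Omega'_D)\wedge\bar X\to0$ in $L^2$ as $D\to\infty$.

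It remains to estimate $\int I$. For $t\geq C_0$ we have
$$|y|_h^2h^n=\max_\alpha\big(2\re(\varkappa\,\Omega\wedge\alpha\wedge\bar X)-|\alpha|_h^2h^n\big).$$
When $h=\Omega$, the maximum is attained at $\alpha=X$. Also $|X|_h^2h^n$ agrees with $\varkappa\,h\wedge X\wedge\bar X$ to first order in $dd^cU$, since the $h$-non-primitive part of $X$ is $O(|dd^cU|)$. Therefore $I$ vanishes to second order in $dd^cU$. With \eqref{R} and \eqref{y}, this gives $|I|\lesssim|X|^2R_U\Omega^n$ for $t\geq C_0$.

Let $\xi_0=1-\xi(t-C_0)$. All terms of $\int\xi_0I$ are $\lesssim\mathcal E(U,\emptyset)$ by \eqref{y}, except possibly
$$\varkappa\int\xi_0\,dd^cU\wedge X\wedge\bar X=\varkappa\int U\,dd^c\xi_0\wedge X\wedge\bar X ,$$
and the right-hand side obeys the same bound. Hence $\int|X+\zeta-y|_h^2h^n\lesssim\mathcal E(U,\emptyset)$. Together with \eqref{y}, this proves the proposition.
\end{proof}

\section{Closed forms of degree one}\label{s4}

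Fix a closed real $1$-form $\gamma$ on $M$. Fix also a function $V_0$ as in Lemma \ref{descent} with $K=12$, and $D_0$ such that $V_0=-12$ for $t\leq-D_0$.

\begin{lemma}\label{MA}
Let $\mu\geq0$ be a smooth compactly supported top-degree form with $\int\mu=1$, and let $\delta>0$. There is an admissible $U$ such that
\begin{equation}\label{class}
\Omega_U\geq\Omega/2,\qquad\cD(U)\lesssim1,\qquad U\leq-3\ \text{ for }t\leq-D_0,
\end{equation}
and such that $\mu\lesssim\Omega_U^n$ outside a set $E$ with $|E|\leq\delta$. The implied constants are independent of $\mu$ and $\delta$.
\end{lemma}

\begin{proof}
Let $0<\varepsilon<1$, and let $N$ be a large integer. On $M\times\R/3N\Z$, choose a leafwise Hermitian form $\hat\omega$ equal to $\Omega$ for $|t|\leq N$. We claim that
\begin{equation}\label{eqMA}
(\hat\omega+dd^cu)^n=e^{\varepsilon u}(\hat\omega^n+\mu),\qquad\hat\omega+dd^cu>0,
\end{equation}
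has a smooth solution with $-K\leq u\leq0$, where $K\geq4$ depends only on $\varepsilon$ and $\mu$.

Replace $\theta$ by a nearby closed form with rational periods. The leaves become compact, and Cherrier's theorem \cite{Ch} solves \eqref{eqMA} uniquely on each of them. The solutions depend smoothly on the leaf, by the implicit function theorem. The bound $-K\leq u\leq0$ comes from the maximum principle. So does the second-order estimate \cite{Ch,TW}, whose constants depend only on $K$ and on local bounds for the data. Evans--Krylov and Schauder theory then bound all leafwise derivatives. Derivatives in $t$ are bounded inductively by differentiating \eqref{eqMA}, because the inverse of the linearized operator has sup-norm at most $1/\varepsilon$. These bounds are uniform as the rational forms tend to $\theta$, and the claim follows.

Take $T$ large in terms of $\varepsilon$ and $\mu$, and $N\geq2T$. On $\{|t-T|\leq T/2\}$ the function
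$$\underline u=-K\frac{\cosh(8n(t-T))}{\cosh(4nT)}$$
satisfies $|dd^c\underline u|\lesssim e^{-T/2}|\underline u|$. It is therefore a subsolution of \eqref{eqMA}, and $u\geq\underline u$. In particular $u\geq-\eta$ on $\{|t-T|\leq2\}$, where $\eta=e^{-3nT}$.

By Lemma \ref{descent}, choose $V$ with $V=-2K-4$ for $t\ll0$ and $\cD(V)\leq\eta^2$. Then enlarge $N$ so that $V$ is constant near $t=-N$. The set $O=\{u<V-\eta\}$ is relatively compact in $\{-N<t<T+2\}$. The comparison principle, which uses only Stokes' formula, gives $\int_O\Omega_V^n\leq\int_O\Omega_u^n$. By \eqref{eqMA},
$$\int_O(1-e^{\varepsilon u})\Omega^n\leq1+n\cD(V).$$
Outside $O$ we have $1-e^{\varepsilon u}\leq|V|+\eta$. So Lemma \ref{basic} i) yields
$$\int_{-N\leq t\leq T+2}\df(\Omega_u)\Omega^n\lesssim1 .$$

Apply the closing operation to $v=(u+V)/2$, with parameters $K,T,\eta$. The function $v^*$ equals $-K$ near $t=-N$, and we extend it by this constant. It is admissible, and $\cD(v^*)\lesssim1$ by \eqref{close}.

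On $\supp\mu\cap\{V>-1\}$ we have $v^*=v-3\eta$, hence $\Omega_{v^*}\geq\Omega_u/2$ and $|u|\leq2|v^*|$. Lemma \ref{basic} i), applied to $V$ and $v^*$, shows that $V>-1$ and $\varepsilon u\geq-1$ on $\supp\mu$ outside a set of measure at most $C(\mu)(\eta^2+\varepsilon)$. Away from this set, $\mu\lesssim\Omega_{v^*}^n$. Take $\varepsilon$ small, $T$ large, and $U=(v^*+V_0)/4$.
\end{proof}

The next lemma rests on the fact that lowering the potential decreases the Dirichlet energy of a class of degree one.

\begin{lemma}\label{energy}
Let $U$ be admissible and satisfy \eqref{class}, and put $h=\Omega_U$. There is $G\in\cH$ with $\|G\|_\cH\lesssim1$ such that
$$\gamma+dG=x+x',\qquad\int|x|_h^2h^n\lesssim1,\qquad\sup|x'|_h\lesssim1 .$$
\end{lemma}

\begin{proof}
Let $F$ be convex, with $F(y)=y$ for $y\geq-1$ and $F=-2$ for $y\leq-3$. Put $U_1=F(U)$, $h_1=\Omega_{U_1}$ and $\psi=U-U_1$. Then $\psi\leq0$ is supported in $\{U\leq-1\}$, and $h_1=\Omega$ for $t\leq-D_0$.

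Put $\gamma_0=\chi(U)\gamma$, where $\chi=1$ on $(-\infty,-\frac23]$ and $\chi=0$ on $[-\frac13,0]$. The form $x'=\gamma-\gamma_0$ is supported in $\{t\geq-D_0\}$, so $|x'|_h\lesssim1$. For $0\leq j\leq n-1$ define
$$e_j=\min\Big\{\int x\wedge Jx\wedge h^j\wedge h_1^{n-1-j}\ :\ x=\gamma_0+dG,\ G\in\cH\Big\}.$$

We first bound $e_0$. Since $\int\Delta U_1\,\Omega^n=0$ and $0\leq2+U_1\leq2$,
$$\int|dU_1|^2\Omega^n\lesssim\int(\Delta U_1)_-\,\Omega^n\lesssim1 .$$
By \eqref{H}, $\int_{U\leq-1/3}e^{-t}\Omega^n\lesssim1$. We also have $\gamma\wedge J\gamma\wedge h_1^{n-1}\lesssim e^{-t}(1+R_{U_1})\Omega^n$, and $R_{U_1}=0$ for $t\leq-D_0$. Taking $G=0$ and using Lemma \ref{basic} ii), we find $e_0\lesssim1$ and $\|\gamma_0\|_{L^2}\lesssim1$.

We claim that $e_{j+1}\leq e_j$. Let $x=\gamma_0+dG$ realize $e_j$, and put $S=h^j\wedge h_1^{n-2-j}$. Then $dJx\wedge h_1\wedge S=0$. By elliptic regularity, all leafwise derivatives of $G$ are in $L^2_{\rm loc}$. Near $\supp\psi$ the form $x$ is closed, so $dJx$ has type $(1,1)$ there. The pointwise mixed Hodge--Riemann relation (see \cite{DN}) gives
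$$dd^c(x\wedge Jx)\wedge S=-(dJx)^2\wedge S\geq0\quad\text{near }\supp\psi .$$
Multiply by $\xi(t+D)\psi\leq0$ and integrate by parts. For large $D$ we obtain
\begin{equation}\label{mono}
\int dd^c\psi\wedge x\wedge Jx\wedge S\leq C(U)\int_{S_{-D}}e^{-t}|x|^2\Omega^n .
\end{equation}
Since $h-h_1=dd^c\psi$, the claim follows once we know that $\int_{t\leq0}e^{-t}|dG|^2\Omega^n$ is finite.

For $t\ll0$ we have $\Delta G=O(e^{-t})$. Let $\varrho=\Phi/(1+\Phi/N)$, a bounded function with $-\Delta\varrho\gtrsim\varrho^2$. Test the equation with $\varrho G$, cut off to $t\ll0$; this is allowed by \eqref{H}. Up to terms bounded independently of $N$, we get
$$\int\big(\varrho|dG|^2+\varrho^2G^2\big)\Omega^n\leq C\int\varrho|G|e^{-t}\Omega^n\leq\frac12\int\varrho^2G^2\Omega^n+C'\int e^{-2t}\Omega^n ,$$
with all integrals taken over $t\ll0$. The last one is finite because $n\geq3$. Letting $N\to\infty$ gives the required finiteness, and the claim follows from \eqref{mono}.

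Thus $e_{n-1}\lesssim1$, and we take the corresponding minimizer $x$. As $h\geq\Omega/2$, we also have $\|x\|_{L^2}\lesssim1$. Hence $\|G\|_\cH\lesssim1$.
\end{proof}

\begin{prop}\label{mult}
There are $G\in\cH$ and a distribution $u$, which is a limit of admissible functions with defect $\lesssim1$, such that $\|G\|_\cH\lesssim1$ and, as currents,
\begin{equation}\label{dom}
(\gamma+dG)\wedge J(\gamma+dG)\lesssim\Omega_u .
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal U$ be the weak closure of the set of admissible functions satisfying the defect bound in \eqref{class}. It is convex, and compact by Lemma \ref{basic} i). Let $\mathcal G\subset\cH$ be the closed ball given by Lemma \ref{energy}.

Let $\Theta\geq0$ be a smooth compactly supported $(n-1,n-1)$-form. Put $\langle\alpha,\alpha'\rangle_\Theta=\int\alpha\wedge J\alpha'\wedge\Theta$ and $A=\min_{G\in\mathcal G}\|\gamma+dG\|_\Theta$. By the minimax theorem \cite{Fan}, it suffices to prove
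\begin{equation}\label{dual}
A^2\lesssim\sup_{u\in\mathcal U}\int\Omega_u\wedge\Theta
\end{equation}
with a constant independent of $\Theta$.

Assume $A>0$. Approximating the minimizer, we find a smooth $1$-form $\alpha$ with $\|\alpha\|_\Theta\leq2A$ and $\langle\alpha,\gamma+dG\rangle_\Theta\geq A^2/2$ for all $G\in\mathcal G$. Apply Lemma \ref{MA} to
$$\mu=\|\alpha\|_\Theta^{-2}\,\alpha\wedge J\alpha\wedge\Theta ,$$
and then Lemma \ref{energy} to the resulting $U$. With $h=\Omega_U$ and $\gamma'=\gamma+dG$, we get $\int_{\cM\setminus E}|\gamma'|_h^2\,\mu\lesssim1$.

Pointwise, $\gamma'\wedge J\gamma'\wedge\Theta\lesssim|\gamma'|_h^2\,h\wedge\Theta$. The Cauchy--Schwarz inequality therefore gives
$$\int_{\cM\setminus E}\alpha\wedge J\gamma'\wedge\Theta\lesssim\|\alpha\|_\Theta\Big(\int_{\cM\setminus E}|\gamma'|_h^2\,\mu\Big)^{1/2}\Big(\int h\wedge\Theta\Big)^{1/2}\lesssim A\Big(\int h\wedge\Theta\Big)^{1/2}.$$
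The integral over $E$ is at most $C(\alpha,\Theta)\delta^{1/2}$, because $\|G\|_\cH\lesssim1$. Letting $\delta\to0$ proves \eqref{dual}.
\end{proof}

\section{Vanishing of cup products}\label{s5}

The functions $u$ and $G$ of Proposition \ref{mult} may be singular. We smooth them on the set where $u$ is not too negative, and remove the rest with a cut-off function. The gluing is Demailly's \cite{De}, and the comparison between charts follows \cite{BK}.

\begin{prop}\label{smooth}
For every large $k$ there are an admissible $U$ with $h=\Omega_U\geq\Omega/2$, a smooth function $\varphi$, and a smooth $1$-form $\gamma^\sharp$ cohomologous to $\gamma$ on $\cM$, with the following properties. The function $\varphi$ equals $0$ for $t\ll0$ and $1$ for $t\gg0$. For $B=\supp d\varphi$, and with constants independent of $k$,
$$|d\varphi|_h^2\lesssim k^{-1},\qquad\sup_B|\gamma^\sharp|_h\lesssim1,\qquad\mathcal E(U,B)\lesssim1 .$$
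\end{prop}

\begin{proof}
\emph{Step 1: averaging in $t$.} Replace $u$ and $G$ by the averages of $e^{-s}u(\cdot,t+s)$ and $G(\cdot,t+s)$ against a fixed bump function of $s$. By convexity, all conclusions of Proposition \ref{mult} persist. Now $u\leq0$ is $\Omega$-plurisubharmonic on every leaf, and \eqref{dom} holds on every leaf. By \eqref{H}, the integral of $G^2\omega^n$ over any plaque at level $t$ is $\lesssim e^{-(n-1)t}$.

By Lemma \ref{descent}, choose $V$ and $D$ such that $\cD(V)\leq1$ and $V=-4k$ for $t\leq-D$. Let $\rho>0$ be very small in terms of $k$ and $D$, and put
$$\ell=|\log\rho|,\qquad\varepsilon=k/\ell,\qquad T=3\log\ell .$$
Fix a finite atlas of $M$, and functions $\chi_i$ supported in its charts with $\sum\chi_i^2=1$. Let $u_i$, $G_i$ and $\alpha_i$ be the convolutions of $u$, $G$ and $\Omega_u$ at radius $\rho$ along the plaques of the $i$-th chart. They are smooth. Jensen's inequality, applied to the admissible functions approximating $u$, gives
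\begin{equation}\label{jensen}
\sum_i\int_{t\leq T+2}\chi_i^2\,\df(\alpha_i)\,\Omega^n\lesssim1+\rho e^{nT}\lesssim1 .
\end{equation}

\smallskip
\emph{Step 2: local estimates.} Let $x$ be a point with $-D\leq t\leq T+2$, and suppose that $u_i(x)\geq-3k$ for some $i$ with $\chi_i(x)\neq0$. On the plaque through $x$, write $\Omega=dd^cP$ with $|P|\lesssim e^t|z-x|^2$. Let $r_0$ be a small multiple of $\min\{1,e^{-t/2}\}$.

The supremum $N(r)$ of $u+P$ on the ball $B_r$ centred at $x$ is convex and non-decreasing in $\log r$. It satisfies $N(\rho)\geq-3k-1$ and $N(r_0)\lesssim1$. Hence $\nu(r)=N(4r)-N(r)$ satisfies
$$\nu(r)\lesssim k\ \text{ for }\rho\leq r\leq r_0/4,\qquad\nu(r)\lesssim\varepsilon\ \text{ for }r\text{ comparable to }\rho .$$
By the sub-mean value inequality, the mean of $|u+P-N(4r)|$ over $B_{2r}$ is $\lesssim\nu(r)$. So the mass of $\Omega_u$ in $B_r$ is $\lesssim r^{2n-2}\nu(r)$. By \eqref{dom} and the Poincar\'e inequality, the mean oscillation of $G$ on $B_r$ is $\lesssim\nu(r)^{1/2}+r$.

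Balls in different charts are comparable. Therefore, for all charts whose cut-off function does not vanish at $x$,
\begin{equation}\label{local}
|u_i-u_j|\lesssim\varepsilon,\qquad|G_i-G_j|\lesssim\varepsilon^{1/2}\qquad\text{at }x .
\end{equation}
If $t\geq0$, the mean of $|G|$ on $B_{r_0/4}$ is $\lesssim e^{t/2}$ by Step 1. Summing the oscillations over the dyadic radii between $\rho$ and $r_0/4$, we get
\begin{equation}\label{Gbound}
|G_j(x)|\lesssim\ell\sqrt k+e^{t/2}.
\end{equation}

\smallskip
\emph{Step 3: gluing.} Define
$$u^\flat=\varepsilon\log\sum_i\chi_i^2e^{u_i/\varepsilon},\qquad G^\flat=\sum_i\chi_i^2G_i,\qquad\gamma^\flat=\gamma+dG^\flat .$$
The function $u^\flat$ lies between the smallest and the largest $u_i$. So $u^\flat\leq0$ and $\int_{S_t}|u^\flat|\omega^n\lesssim e^{-(n-1)t}$.

On $O=\{u^\flat\geq-3k,\ -D\leq t\leq T+2\}$, the weights $p_i=\chi_i^2e^{(u_i-u^\flat)/\varepsilon}$ sum to $1$ and are comparable to $\chi_i^2$, by \eqref{local}. We have $\chi_i^2dd^c\log\chi_i^2\geq-C\omega$. The convexity of $\log\sum e^{y_i}$ gives the first of the following inequalities on $O$:
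\begin{equation}\label{glued}
\Omega_{u^\flat}\geq\alpha^\flat-C\varepsilon\omega,\qquad\gamma^\flat\wedge J\gamma^\flat\lesssim\alpha^\flat+\varepsilon\omega,\qquad\text{where }\alpha^\flat=\sum_ip_i\alpha_i .
\end{equation}
The second follows from \eqref{dom}, \eqref{local} and Jensen's inequality. We take $\rho$ so small that $C\varepsilon\omega\leq\Omega/10$ for $t\geq-D$.

Apply the closing operation to $v=(u^\flat+V)/2$, with $K=k$, the level $T$ above and $\eta=e^{-T}$. The weight $p$ in \eqref{close} vanishes outside $O$. Put
$$U=\frac{v^*}4+\frac{(v^*)^2}{16k},\qquad\varphi=\varphi_0(v^*/k),\qquad\gamma^\sharp=\gamma+d\big((1-\xi(t-T+2))G^\flat\big),$$
where $\varphi_0=0$ on $(-\infty,-\frac12]$ and $\varphi_0=1$ on $[-\frac14,\infty)$.

By \eqref{conv} and \eqref{glued}, $U$ is admissible, $h\geq\Omega/2$, and $h\geq(8k)^{-1}dv^*\wedge d^cv^*$. Hence $|d\varphi|_h^2\lesssim1/k$. On $B\cap\{t\leq T\}$ we have $p=1$, so $h\gtrsim\alpha^\flat$ and $|\gamma^\flat|_h\lesssim1$. On $B\cap S_{T-2}$, \eqref{Gbound} and $e^T=\ell^3$ give $|G^\flat|e^{-t/2}\lesssim1$. For $t\geq T-1$ we have $\gamma^\sharp=\gamma$. Thus $|\gamma^\sharp|_h\lesssim1$ on $B$.

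\smallskip
\emph{Step 4: the bound on $\mathcal E$.} We have $|U|\leq|v|+3\eta$ and $\int_{S_t}|v|\omega^n\lesssim e^{-(n-1)t}$. This bounds the first integral in $\mathcal E$. Since $v\leq-1$ on $B$, it also gives
$$\int_{B\cap\{t\geq-C_0\}}e^{-\sigma t}\Omega^n\lesssim\int_{-C_0}^\infty e^{(1-\sigma)t}dt\lesssim1 .$$

For the remaining term we use Lemma \ref{basic} iii). Take $e^{T_1}$ to be a large fixed multiple of $k$, and $w$ comparable to $e^{-\sigma(t-T_1)}$ for $t\geq T_1$. Then $e^{-\sigma t}\lesssim w$ for $t\geq-C_0$, and $we^{(n-1)t}\leq C(k)e^{t/10}$. By \eqref{close}, \eqref{jensen}, \eqref{glued} and the convexity of $\df$,
$$\int w\,\df(h)\Omega^n\lesssim1+C(k)e^{T/10}\big(\varepsilon+e^{-T/2}+e^{-(n-2)T}\big).$$
Moreover,
$$\int_{t\geq T_1}|U|e^{-t}w\,\Omega^n\lesssim1+C(k)\,\eta\,e^{T/10}.$$
Since $e^{T/10}\varepsilon=k\ell^{-7/10}$, all terms containing $C(k)$ tend to $0$ as $\rho\to0$. Hence $\int wR_U\Omega^n\lesssim1$ for small $\rho$.
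\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We must show that $\Fl(\gamma\wedge b\wedge b')=0$. Replace $b$ and $b'$ by the representatives of Proposition \ref{poly}. A term $\Omega\wedge Y$ contributes no flux. Indeed, it agrees for $t\gg0$ with the closed form $\Omega'\wedge Y$, which vanishes for $t\ll0$. It therefore suffices to prove $\Fl(\gamma\wedge X\wedge X')=0$, where $X$ and $X'$ are closed, primitive, polynomial and of pure type.

Take $U,\varphi,\gamma^\sharp,B$ from Proposition \ref{smooth}, and then $\zeta,\zeta'$ from Proposition \ref{hodge}. The form $d\varphi\wedge\gamma^\sharp$ is smooth, closed and compactly supported. The closed form $X+\zeta$ is an $L^2_{\rm loc}$-limit of smooth closed forms: average it over translations in $t$ and over flows of vector fields lifted from $M$. As $\zeta$ and $\zeta'$ are limits of exact forms, we obtain
$$\Fl(\gamma\wedge X\wedge X')=\int d\varphi\wedge\gamma^\sharp\wedge(X+\zeta)\wedge(X'+\zeta').$$
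The integrand is supported in $B$. By the two propositions and the Cauchy--Schwarz inequality,
$$|\Fl(\gamma\wedge X\wedge X')|\lesssim k^{-1/2}\,\mathcal E(U,B)\lesssim k^{-1/2}.$$
Letting $k\to\infty$ completes the proof.
\end{proof}

\section{K\"ahler homotopy types}\label{s6}

Let $\lambda=e^a\colon\Gamma\to\R_{>0}$ be the homothety character. We write $H^k(M,\lambda^s)$ for the cohomology of $d_s$. It is the cohomology of a rank one local system, so it depends only on the homotopy type of $M$ and on $s[\theta]$.

\begin{lemma}\label{jump}
If $M$ is homotopy equivalent to a compact K\"ahler manifold, then $\omega$ is liftable.
\end{lemma}

\begin{proof}
For a compact K\"ahler manifold, the set of rank one local systems with $\dim H^k\geq j$ is a finite union of torsion translates of subtori \cite{Wa}. The same then holds for $M$, and for the intersections of these sets with $\operatorname{Hom}(\Gamma,\C^*)$. The character $\lambda$ is injective on $\Gamma$, so it lies in no torsion translate of a proper subtorus. Hence all twisted Betti numbers take their generic values at $\lambda$.

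It follows that the differentials of the cellular cochain complex of $M$ with coefficients in $\R[\Gamma]$ have their generic ranks at $\lambda$. By Cramer's rule, every real cocycle at $\lambda$ is the specialization of a cocycle with coefficients in $\R[\Gamma]$. The latter complex computes $H^*_c(\hat M;\R)$, and specialization is the map $c\mapsto\sum_ge^{-a(g)}g^*c$. This gives \eqref{lift}.
\end{proof}

\begin{lemma}\label{one}
Suppose that $H^1(M,\lambda^s)\neq0$ for all $s$. Then, for all but countably many $s$ with $\re s=(1-n)/2$, the cup product
$$H^1(M,\lambda^s)\times H^1(M,\lambda^{\bar s})\to H^2(M,\lambda^{1-n})$$
is non-zero.
\end{lemma}

\begin{proof}
Use facts a)--c) of Section \ref{s3} with $k=1$. On the line $\re s=(1-n)/2$, the kernel of $P_s$ is non-zero and consists of the solutions of $d_sx=d_s^\dagger x=0$. So on any large disc there is a non-zero meromorphic family $x(s)$ of solutions. By \eqref{KI} and analytic continuation, both of its pure-type components are $d_s$-closed.

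For all but countably many $s$ on the line, we thus have a non-zero $d_s$-closed $1$-form $x$ of pure type. Then $\int_Mx\wedge\bar x\wedge\omega^{n-1}\neq0$. Since $d_{n-1}\omega^{n-1}=0$, the form $x\wedge\bar x$ is not $d_{1-n}$-exact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $M$ is homotopy equivalent to a compact K\"ahler manifold $N$, with K\"ahler class $\kappa$, and identify their cohomology rings. Theorem \ref{B} applies by Lemma \ref{jump}. Let $\alpha\neq0$ be the holomorphic $1$-form on $N$ whose real part represents $[\theta]$, and take $[\gamma]=[\operatorname{Im}\alpha]$.

If $n$ is odd, take $b=b'=\kappa^{(n-1)/2}$. Theorem \ref{B} gives $\int_Ni\alpha\wedge\bar\alpha\wedge\kappa^{n-1}=0$, which is absurd.

Let $n$ be even and $b_1(M)\neq2$. As $b_1(N)$ is even and positive, $N$ has a holomorphic $1$-form $\alpha'$ linearly independent of $\alpha$. Theorem \ref{B} extends to complex classes by linearity. Taking $b=\alpha'\wedge\kappa^{(n-2)/2}$ and $b'=\bar b$, we get
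$$\int_N\alpha\wedge\bar\alpha\wedge\alpha'\wedge\bar\alpha'\wedge\kappa^{n-2}=0 ,$$
so $\alpha\wedge\alpha'=0$. By the Castelnuovo--de Franchis theorem, $\alpha$ is pulled back by a holomorphic map with connected fibres onto a curve of genus at least two.

This map induces a surjection of $\pi_1(N)$ onto the orbifold fundamental group $\Pi$ of the curve, with finitely generated kernel \cite{CKO}. The character $\lambda$ factors through $\Pi$. We have $H^1(\Pi,\lambda^s)\neq0$ for all $s$, and $H^2(\Pi,\lambda^{1-n})=0$.

The inflation map $H^1(\Pi,\lambda^s)\to H^1(N,\lambda^s)$ is always injective. It is bijective for all but countably many $s$, because the first cohomology of the kernel is finite dimensional. For those $s$ on the line $\re s=(1-n)/2$, the cup product in Lemma \ref{one} factors through $H^2(\Pi,\lambda^{1-n})=0$. This contradicts the lemma.
\end{proof}

\end{document}
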